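# Almost every contracting Lorenz map is regular or stochastic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every monotone family of contracting Lorenz maps with negative Schwarzian derivative, almost every map is either hyperbolic or satisfies the Collet–Eckmann condition at both critical values. In the second case there is a unique physical measure, which is absolutely continuous and exponentially mixing up to a finite period. The critical exponents are arbitrary real numbers greater than 1 and may differ on the two sides. In particular, infinitely renormalizable parameters have measure zero. For these families this proves two conjectures of Martens and de Melo.

## 1. Introduction

Contracting Lorenz maps are the one-dimensional quotients of the flows studied by Rovella [Ro]. Their ergodic theory has been developed for specially selected parameters, or under growth assumptions on the critical orbits. We describe the dynamics at almost every parameter, as Palis's programme [Pa] asks.

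### Setting

A *contracting Lorenz map* $f$ consists of two increasing $C^1$ branches $f_-:[-1,0]\to\mathbb R$ and $f_+:[0,1]\to\mathbb R$, of class $C^3$ away from $0$, such that:

- **(L1)** For some $s_\pm>1$ we have $f'(x)\asymp|x|^{s_\pm-1}$ when $\pm x>0$, and $|f''/f'|\le C/|x|$.
- **(L2)** The Schwarzian derivative satisfies $Sf\le0$.
- **(L3)** The critical values $v^\pm=f_\pm(0)$ satisfy $-1<v^+<0<v^-<1$, the *core* $I=[v^+,v^-]$ is forward invariant, $f(-1)\le-1$ and $f(1)\ge1$.

In the usual normalization $\pm1$ are repelling fixed points. The minimum principle then gives $f(x)<x$ on $(0,1)$ and $f(x)>x$ on $(-1,0)$, so the core is automatically invariant. For $\sigma=\pm$ and $n\ge1$ put
$$x_n^\sigma=f^{n-1}(v^\sigma),\qquad D_n^\sigma=Df^{n-1}(v^\sigma).$$

A one-parameter family $(f_t)$ of such maps is *monotone* if the following hold. Each branch is $C^1$ in $(t,x)$, with $\partial_tf_t(x)>0$ for $|x|<1$. The derivative $f_t'(x)$ is $C^1$ in $(t,x)$ for $x\neq0$. Locally uniformly in $t$,
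$$|\partial_x\log f_t'(x)|\le C/|x|,\qquad |\partial_t\log f'_t(x)|\le C\log(e/|x|).\tag{1.1}$$
The exponents may depend on $t$. An example is any line $(a+t,b+t)$ in the standard family
$$f_{a,b}(x)=\begin{cases}a-(1+a)|x|^{s_-},&x<0,\\ b+(1-b)x^{s_+},&x>0,\end{cases}\qquad -1<b<0<a<1.$$

We call $f$ *regular* if both critical orbits converge to hyperbolic attracting cycles, the basins of these cycles have full measure in $I$, and $f$ is uniformly expanding on the rest of $I$ (along orbits, until they hit $0$).

We call $f$ *stochastic* if:

- **(S1)** For both signs, $\liminf\frac1n\log D_n^\pm>0$. For every $\alpha>1$, $|x_n^\pm|\ge n^{-\alpha}$ for all large $n$.
- **(S2)** There is a unique absolutely continuous invariant probability $\mu$ on $I$. It is ergodic. Almost every point of $I$ lies in its basin and has positive lower Lyapunov exponent.
- **(S3)** The measure $\mu$ comes from a Young tower with exponential tails. Hence, for some $d\ge1$, it is an average of $d$ probabilities for which $f^d$ has exponential decay of correlations and satisfies the central limit theorem for Hölder observables.

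### Results

**Theorem A.** *In every monotone family, $f_t$ is regular or stochastic for Lebesgue almost every $t$.*

**Corollary B.** *Let $(f_\lambda)$ be a family of contracting Lorenz maps with parameters in $\mathbb R^k$, whose branches depend continuously on $\lambda$ in the $C^1$ topology.*

1. *Suppose the parameter domain is open and the family is monotone along all lines of some fixed direction, as the standard family is. Then almost every $f_\lambda$ is regular or stochastic, and the infinitely renormalizable parameters have measure zero.*
2. *Suppose instead that the domain is compact and $\pm1$ are repelling fixed points, with no monotonicity assumed. Let $m_t(x)=(x+t)/(1+tx)$. Then the same conclusions hold for the family $(m_t\circ f_\lambda)_\lambda$, for almost every small $t$.*

### Previous results

Rovella [Ro] constructed positive measure sets of Collet–Eckmann parameters near maps with preperiodic critical orbits. For these parameters Metzger [Me] obtained physical measures and stochastic stability. Alves and Soufi [AS] obtained exponential tails, limit laws and statistical stability; see also [AK].

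Cui and Ding [CD] obtained an absolutely continuous invariant measure assuming $D_n^\pm\to\infty$. Ji [Ji] proved stochastic stability assuming summability and mixing. Brandão, Palis and Pinheiro [BPP] proved finiteness of attractors, which does not give physical measures.

Martens and de Melo [MM, Proposition 1.11] proved that hyperbolic maps are open and dense in monotone families. They made two conjectures about measure:

- In a monotone family, the infinitely renormalizable parameters have measure zero [MM, Conjecture 1.20].
- In a generic two-parameter family, almost every map is hyperbolic or has positive Lyapunov exponents [MM, Conjecture 1.21].

For contracting maps, Corollary B proves the first conjecture, with monotonicity understood in the differentiable sense above. Within the class (L1)–(L3), it proves the second for all monotone families, and for almost every perturbation as in part 2 of an arbitrary family. We do not address Baire genericity or a prescribed non-monotone curve.

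For unimodal maps, the regular or stochastic dichotomy is due to Lyubich [Ly], with extensions in [ALM, AM, Cl]. Those proofs use holomorphic methods and need an even integer exponent. Our proof is real and handles two critical orbits.

### Method

A density argument (§3) shows that, at almost every parameter, critical returns with Koebe space are strongly expanding. It is a quantitative version of the closing argument in [MM], in the spirit of [Sw, ALS].

The main difficulty is to produce Koebe space. We have no a priori bounds, and Lorenz maps can have wandering intervals. In §4 we show that at every small scale at least one side of $0$ gains a large factor, while the other loses at most a bounded factor. This yields a form of the backward contraction of [RL, BRSS].

In §5 we deduce expansion estimates like those of [Sh]. In §6 a martingale argument turns them into exponential growth, both in parameter space and in phase space. It uses the distortion sums of [Ts, GS]. Section 7 completes the proof.

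## 2. Preliminaries

Write $B(x,r)=(x-r,x+r)$ and $B_\delta=B(0,\delta)$. The letters $c,C$ denote positive constants that may change. The symmetry $(x,t)\mapsto(-x,-t)$ exchanges the two signs. When we say that $f^n$ is continuous on an interval, we mean that no earlier image of that interval contains $0$.

In a monotone family, $M_n=\partial_tx_n^\sigma$ satisfies
$$M_1=b_0,\qquad M_{n+1}=f_t'(x_n^\sigma)M_n+b_n,\qquad c\le b_n\le C,\tag{2.1}$$
locally uniformly in $t$.

Call $f$ *admissible* if it has no neutral cycle in $I$, and no critical orbit lands on $0$ or on a repelling cycle. Call $0^\sigma$ *tame* if the sequence of signs of $x_n^\sigma$, its itinerary, is eventually periodic. We will repeatedly use the following observation.

**(Trap)** If an iterate of an admissible map sends a one-sided neighbourhood of $0^\sigma$ continuously into itself, then $0^\sigma$ is tame.

**Lemma 1.** *Almost every map in a monotone family is admissible. For an admissible map, $0^\sigma$ is tame if and only if its orbit converges to a hyperbolic attracting cycle not containing $0$.*

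*Proof.* Since $M_n>0$, the parameters for which the critical orbit first hits $0$ at time $n$ are isolated. If $x_{n+m}=x_n$ is repelling, then $M_{n+m}>M_n$ by (2.1), so these parameters are also isolated for each $n,m$.

The solutions of $f_t^m(x)=x$ form locally a $C^1$ graph $t=t(x)$, whose critical points are the neutral solutions. Its critical values have measure zero by Sard's theorem. This proves the first assertion.

If the itinerary is eventually $p$-periodic, each sequence $(x_{i+kp})_k$ is eventually monotone. The limits form a cycle. By admissibility, this cycle avoids $0$ and is neither neutral nor repelling. The converse is clear. ∎

### Inverse branches

An *inverse branch* is a composition of the maps $f_-^{-1}:(-1,v^-)\to(-1,0)$ and $f_+^{-1}:(v^+,1)\to(0,1)$. If $\psi$ is an inverse branch on an interval $T$, then $(\psi')^{-1/2}$ is positive and concave, by (L2). This gives the one-sided Koebe inequality
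$$\psi'(y)\ge\psi'(x)\Big(\frac{x-e}{y-e}\Big)^2\quad\text{if $e\in\partial T$ and $x$ lies between $e$ and $y$.}\tag{K}$$
In particular, if $B(x,\rho)\subset T$, then $\psi(B(x,\rho))\supset B(\psi(x),\rho\psi'(x)/4)$ and $|\psi''/\psi'|(x)\le2/\rho$.

Let $f$ be admissible. Let $\psi_n^\sigma$ be the inverse branch of $f^{n-1}$ sending $x_n^\sigma$ to $v^\sigma$, and let $T_n^\sigma\subset(-1,1)$ be its maximal domain. For $y\in T_n^\sigma$ with $\sigma(y-x_n^\sigma)\ge0$, put
$$\varphi_n^\sigma(y)=|f_\sigma^{-1}(\psi_n^\sigma(y))|.$$
Thus $f^n$ maps the interval between $0$ and $\sigma\varphi_n^\sigma(y)$ continuously onto the interval between $x_n^\sigma$ and $y$.

**Lemma 2.** *If the right endpoint of $T_n^\sigma$ is not $1$, it equals $x_m^-$ for some $m<n$ such that*
$$T_n^\sigma\subset T_m^-,\qquad x^\sigma_{n-m}=-\varphi_m^-(x_n^\sigma),\qquad -\varphi_m^-(T_n^\sigma)\cup\{0\}\subset T^\sigma_{n-m}.$$
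*The symmetric statement holds for the left endpoint, with $x_m^+$ and $\varphi_m^+$.*

*Proof.* We have $T^\sigma_1=(-1,1)$. The interval $T^\sigma_{j+1}$ is the image of the component of $T^\sigma_j\setminus\{0\}$ containing $x^\sigma_j$, intersected with $(-1,1)$. By (L3), every endpoint is $\pm1$ or a point of a critical orbit, so no endpoint is $0$.

Let $n-m$ be the last $j<n$ with $x_j^\sigma<0$ and $0\in T_j^\sigma$. If there is none, the right endpoint remains $1$. Otherwise, by induction on $i=1,\dots,m$, the interval $T^\sigma_{n-m+i}$ lies in $T_i^-$, has right endpoint $x_i^-$, and follows the same branches as that point. ∎

### Two classical facts

For admissible $f$, let $\Lambda$ be $I$ minus the open basins of the hyperbolic attracting cycles. It is compact, and $f(\Lambda\setminus\{0\})\subset\Lambda$.

First, *every attracting cycle in $I$ attracts a critical orbit*. This is Singer's argument [MS]. Consider the maximal branch of $f^m$ at an attracting point of period $m$. By the minimum principle, $Df^m<1$ on one whole side of that point. The image of the endpoint on that side is then attracted and cannot be $\pm1$. So it belongs to a critical orbit.

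Second, for every $\delta>0$ there are $c_\delta,\lambda_\delta>0$ such that
$$Df^n(z)\ge c_\delta e^{\lambda_\delta n}\quad\text{if }z,\dots,f^{n-1}(z)\in\Lambda\setminus B_\delta.\tag{M}$$
Indeed, Mañé's theorem [Ma] says that a compact invariant set of a $C^2$ interval map is uniformly expanding if it contains no critical point and all its cycles are hyperbolic repelling. Apply it to the points of $\Lambda$ that never enter $B_\delta$, after modifying $f$ away from this set. Compactness extends the estimate to finite orbit segments.

## 3. A closing lemma with windows of definite size

For $0<\eta\le1$, call $n$ *$\eta$-good* for $\sigma$ if
$$T_n^\sigma\supset B(x_n^\sigma,\eta|x_n^\sigma|)\ \cup\ \sigma\cdot(0,\eta|x_n^\sigma|).$$
When $\sigma x_n^\sigma>0$, no space beyond $0$ is required. This will be essential in §4.

**Proposition 3.** *For almost every $t$, the map $f_t$ is admissible and satisfies:*

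**(G)** *If $0^\sigma$ is not tame, then for all $\eta$ and $A$, only finitely many $\eta$-good times satisfy $D_n^\sigma|x_n^\sigma|^{s_\sigma-1}\le A$.*

*Proof.* Take $\sigma=+$ and $s=s_+$. Let $N$ be the set of admissible parameters for which $0^+$ is not tame. Suppose (G) fails for this sign at a point of $N$, say $t=0$, with constants $\eta,A$. We show that $0$ is not a density point of $N$. The proposition then follows from Lebesgue's density theorem.

Write $f=f_0$, and let $n\to\infty$ through the offending times. For $1\le j\le n$, let $\chi_j$ be the inverse branch on $T_n$ sending $x_n$ to $x_j$. Put
$$r=|x_n|,\qquad d_j=\chi_j'(x_n),\qquad \ell_j=rd_j,\qquad \tau=\Big(\sum_{j=1}^n\ell_j^{-1}\Big)^{-1}\le r.$$

*Step 1: $n\tau\to0$.* Suppose $n\tau\ge\varepsilon$ infinitely often. Then at least half of the $\ell_j$ are at least $\varepsilon/2$. For these $j$, (K) gives $\chi_j(T_n)\supset B(x_j,\varepsilon')$, where $\varepsilon'=\eta\varepsilon/8$.

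By the pigeonhole principle, two such indices $i<i+p\le3n/4$ satisfy $|x_i-x_{i+p}|<\varepsilon'$, with $p$ bounded independently of $n$. All points of $B(x_i,\varepsilon')$ share an itinerary for $n-i$ steps. Since $x_{i+p}$ is one of them, this itinerary is $p$-periodic.

Pass to a subsequence on which $p$ is constant and $x_i\to y$. Every point of $B(y,\varepsilon'/2)$ then has an infinite periodic itinerary. Some $x_i$ is such a point, contradicting $0\in N$.

*Step 2: coordinates.* Fix a small $\lambda\le\eta/2$, to be chosen independently of $n$. Constants may depend on $\eta$ and $A$, but depend on $\lambda$ only when indicated.

Let $Y$ be the closed convex hull of $B(x_n,\eta r/2)\cup[\lambda r/4,\lambda r]$. Then $|Y|\le2r$, and $Y$ is at distance at least $\lambda r/4$ from $\partial T_n$. By (K), and because $0\notin\chi_j(T_n)$ for $j<n$, we have on $Y$
$$cd_j\le\chi_j'\le C_\lambda d_j,\qquad |\chi_j|\ge c_\lambda\ell_j\quad(j<n).\tag{3.1}$$

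Let $z\in[0,\lambda r]$, with $0$ read as $0^+$. Then $f(z)-x_1\le C(\lambda r)^s\le C\lambda^s\ell_1$. For small $\lambda$ we can therefore write $f(z)=\chi_1(y_0)$ with $y_0\in B(x_n,\eta r/2)$.

Call $(t,z)$ *confined* if $z_j:=f_t^j(z)=\chi_j(y_j)$ with $y_j\in Y$, for all $1\le j\le n$. In that case
$$\chi_j(y_j)-\chi_j(y_{j-1})=f_t(z_{j-1})-f(z_{j-1}).\tag{3.2}$$
So $y_0,\dots,y_n$ is a monotone sequence, ending at $y_n=f_t^n(z)$. Consequently, along a path of pairs $(t,z)$, confinement persists until $f_t^n(z)$ reaches $\partial Y$.

If $(t,0)$ is confined, the right side of (3.2) has modulus at least $c|t|$. Hence
$$2r\ge|y_n-y_0|\ge c_\lambda|t|\sum_jd_j^{-1}=c_\lambda r|t|/\tau .$$
Thus $t\mapsto x_n(t)$ maps an interval $\omega\subset[-C_\lambda\tau,C_\lambda\tau]$ onto $Y$, and $(t,0)$ is confined for $t\in\omega$.

*Step 3: derivatives.* Let $(t,z)$ be confined, with $t\in\omega$. Let $e$ be the endpoint of $T_n$ from which the $y_i$ move away. By (K),
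$$\prod_{i=j}^{n-1}f'(z_i)=\frac1{\chi_j'(y_j)}\prod_{i=j+1}^n\frac{\chi_i'(y_{i-1})}{\chi_i'(y_i)}\le\frac{C}{d_j}\Big(\frac{y_n-e}{y_0-e}\Big)^2\le\frac C{d_j}.$$
By (1.1), (3.1) and Cauchy–Schwarz, replacing $f'$ by $f_t'$ changes the logarithm of the product by at most
$$C|t|\sum_{i=j}^{n-1}|z_i|^{-1/2}\le C_\lambda\tau\sum_i\ell_i^{-1/2}\le C_\lambda(n\tau)^{1/2}\longrightarrow0.$$
So for large $n$,
$$Df_t^{n-j}(z_j)\le C/d_j,\tag{3.3}$$
with $C$ independent of $\lambda$.

*Step 4: the window.* By (2.1) and (3.3), $\partial_tx_n\le Cr/\tau$ on $\omega$. Hence
$$\omega'=\{t\in\omega:\lambda r/3\le x_n(t)\le\lambda r/2\}$$
has length at least $c\lambda\tau$.

Let $t\in\omega'$. Since $|t|\log(e/\lambda r)\le C_\lambda\tau^{1/2}\to0$, (1.1) gives $f_t(z)-f_t(0^+)\le C(\lambda r)^s$ for $z\in[0,\lambda r]$. As $z$ increases from $0$, and as long as $(t,z)$ is confined, (3.3) gives
$$0\le f_t^n(z)-x_n(t)\le CD_n(\lambda r)^s\le C\lambda^sr\le\lambda r/4,$$
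provided $\lambda$ was chosen small enough. This is where $s>1$ is used.

So confinement persists, and $f_t^n$ maps $(0,\lambda r]$ continuously into itself. By (Trap), $\omega'\cap N=\emptyset$. Since $\omega'$ occupies a fixed proportion of $[-C_\lambda\tau,C_\lambda\tau]$ and $\tau\to0$, the parameter $0$ is not a density point of $N$. ∎

## 4. Backward contraction

In §§4–5, $f$ is an admissible map satisfying (G). A tame critical orbit avoids a neighbourhood of $0$. So (G) applies to every critical orbit that enters a sufficiently small $B_\delta$. Moreover, the first time at which a critical orbit enters $B_\delta$ tends to infinity as $\delta\to0$.

Call $n$ a *cutting time* for $\sigma$ if $0\in T_n^\sigma$ and $\sigma x_n^\sigma<0$. If $m<n$ are cutting times, then
$$\varphi_n^\sigma(y)<\varphi_m^\sigma(0)\quad\text{throughout the domain of }\varphi_n^\sigma,\tag{4.1}$$
because $f^m$ sends $\sigma\varphi_m^\sigma(0)$ to $0$. Define
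$$Z^\sigma(\delta)=\sup\{\varphi_n^\sigma(y):\ n\text{ is a cutting time for }\sigma,\ |x_n^\sigma|<\delta,\ |y|<\delta\},$$
with $\sup\emptyset=0$. This is nondecreasing in $\delta$.

Let $n^\sigma(\delta)$ be the first cutting time with $|x_n^\sigma|<\delta$. Call the side $\sigma$ *free at $\delta$* if this time does not exist, or if $T^\sigma_{n^\sigma(\delta)}\supset B_\delta$.

**Lemma 4.** *If $\sigma$ is not free at $\delta<1$, then $-\sigma$ is free at $\delta$ and $Z^{-\sigma}(\delta)\ge\delta$.*

*Proof.* Take $\sigma=-$ and $n=n^-(\delta)$. By Lemma 2, the right endpoint of $T_n^-$ is $1$ or the value at an earlier cutting time. So it is at least $\delta$.

The left endpoint is therefore some $x_m^+\in(-\delta,0)$, where $m<n$ is a cutting time for $+$. By Lemma 2, $n-m$ is a cutting time for $-$. Minimality of $n$ gives
$$\delta\le x^-_{n-m}=\varphi_m^+(x_n^-)\le Z^+(\delta).$$
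We also have $n^+(\delta)<n^-(\delta)$. If $+$ were not free, the same argument would give the opposite inequality. ∎

**Lemma 5.** *Let $\varepsilon>0$. For all sufficiently small $\delta$, if $\sigma$ is free at $\delta$, then*
$$Z^\sigma(\delta/2)\le\varepsilon\max\{\delta,Z^\sigma(2\delta)\}.$$

*Proof.* Take $\sigma=-$, omit it from the notation, and put $s=s_-$. We may assume that $n_0=n^-(\delta)$ exists.

Put $y_0=x_{n_0}$. Given $n_k$, let $y_{k+1}$ be the right endpoint of $T_{n_k}$. While $y_{k+1}<2\delta$, Lemma 2 gives a cutting time $n_{k+1}<n_k$ with $y_{k+1}=x_{n_{k+1}}$. We obtain
$$0<y_0<\dots<y_N<2\delta\le y_{N+1},\qquad T_{n_k}\supset(-\delta,y_{k+1}).$$
For $0\le k\le N$ set
$$\gamma_k=\min\{y_{k+1},2\delta\}-y_k,\qquad d_k=1/D_{n_k},\qquad g_k=v^--\psi_{n_k}.$$
On $[-\delta/2,y_k]$ we have $g_k\asymp\varphi_{n_k}^s$. Also $g_k(y_k)=0$ and $|g_k'(y_k)|=d_k$. Using the space on the left and on the right respectively, (K) gives
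$$|g_k'|\le36d_k\ \text{ on }[-\delta/2,y_k],\qquad g_k(y_k-\gamma_k/4)\ge d_k\gamma_k/8.\tag{4.2}$$
By (4.1), $Z(\delta/2)\le\varphi_{n_0}(-\delta/2)$. Hence
$$Z(\delta/2)^s\le C\delta d_0,\qquad d_k\gamma_k\le CZ(2\delta)^s.\tag{4.3}$$

*Claim.* Given $0<\kappa<1/2$, if $\delta$ is small then $d_{k-1}\le\kappa d_k$ for $1\le k\le N$.

Suppose $d_{k-1}>\kappa d_k$. Put $p=n_{k-1}-n_k$, $\gamma=y_k-y_{k-1}$ and $y_*=y_{k-1}-\gamma/4$. By Lemma 2,
$$x_p=-\varphi_{n_k}(y_{k-1}),\qquad T_p\supset[-\varphi_{n_k}(y_*),0).$$

We first show that $p$ is a good time. By (4.1) and (4.2),
$$g_k(y_*)\ge g_{k-1}(y_*)\ge\kappa d_k\gamma/8 .$$
Since $|g_k'|\le36d_k$, there is a point of $[y_*,y_k-c\kappa\gamma]$ where $|g_k'|\ge c\kappa d_k$. This point is at distance at least $c\kappa\gamma$ from both ends of $T_{n_k}$. So (K) gives $|g_k'|\ge c_\kappa d_k$ on all of $[y_*,y_k]$. Therefore
$$g_k(y_*)-g_k(y_{k-1})\ge c_\kappa d_k\gamma\ge c_\kappa g_k(y_{k-1}).$$
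By (L1), $\varphi_{n_k}(y_*)\ge(1+\eta)|x_p|$ for some $\eta=\eta(\kappa)>0$. Thus $p$ is $\eta$-good.

The chain rule gives
$$D_pf'(x_p)=|g_k'(y_{k-1})|/d_{k-1}\le36/\kappa .$$
By (G), $p$ is bounded in terms of $\kappa$.

If the claim failed for arbitrarily small $\delta$, a single $p$ would therefore occur along a sequence $\delta\to0$. By (4.1), $\varphi_m(0)$ decreases to a limit $a$ along the cutting times. Since $|x_p|<\varphi_{n_k}(0)$ and $n_k\to\infty$, we have $a>0$. The map $f^p$ is continuous on $[-\varphi_{n_{k-1}}(0),0)$, and
$$f^p(-\varphi_{n_{k-1}}(0))=-\varphi_{n_k}(0).$$
In the limit, $f^p(-a)=-a$. As $x_p<0$, the map $f^p$ sends $[-a,0)$ into itself. By (Trap), $0^-$ is tame, a contradiction. This proves the claim.

Since $\sum\gamma_k>\delta$, some $k$ satisfies $\gamma_k\ge2^{-k-1}\delta$. If $k\ge1$, the claim and (4.3) give
$$Z(\delta/2)^s\le C(2\kappa)^kZ(2\delta)^s,$$
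which suffices when $\kappa$ is small. If $k=0$, then $n_0$ is $\frac12$-good. By (G), $d_0=o(\delta^{s-1})$, and (4.3) gives $Z(\delta/2)=o(\delta)$. ∎

**Proposition 6.** *$Z^\pm(\delta)=o(\delta)$ as $\delta\to0$.*

*Proof.* Fix $0<\theta\le1/16$ and put $a_k^\sigma=4^kZ^\sigma(4^{-k})$. Always $a_{k+1}^\sigma\le4a_k^\sigma$. For large $k$, apply Lemmas 4 and 5 at $\delta=4^{-k}/2$:

- If $\sigma$ is free, then $a^\sigma_{k+1}\le\theta\max\{\frac12,a_k^\sigma\}$.
- If $\sigma$ is not free, then $-\sigma$ is free and $a_k^{-\sigma}\ge\frac12$.

Let $P_k=\max\{\theta,a_k^+\}\max\{\theta,a_k^-\}$. If $\max_\sigma a_k^\sigma\ge\frac12$, then some free side has $a_k^\sigma\ge\frac12$. Its factor in $P_k$ is multiplied by at most $2\theta$, and the other factor by at most $4$. Thus $P_{k+1}\le P_k/2$.

Since $P_k\ge\theta^2$, we eventually reach a $k$ with both $a_k^\sigma<\frac12$. Then both sides are free, and by induction $a_j^\pm\le\theta/2$ for all $j>k$. As $\theta$ is arbitrary, the result follows. ∎

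## 5. Expansion

From now on $s=\max\{s_+,s_-\}$.

**Proposition 7.** *There is a function $K(\delta)$, tending to infinity as $\delta\to0$, with the following property. If $\delta$ is small and $x\in B_\delta\setminus\{0\}$ first returns to $B_\delta$ at time $n$, then*
$$Df^n(x)\ge K(\delta)\,(|x|/\delta)^{s-1}.\tag{5.1}$$

*Proof.* Fix a large $Q$ and let $\delta$ be small. We claim that the inverse branch $\psi$ sending $f^n(x)$ to $f(x)$ is defined on $B_{Q\delta}$.

Otherwise, pull $B_{Q\delta}$ back along the orbit until the first failure. This occurs at some $f^j(x)$ with $1\le j<n$, say with $f^j(x)<0$. The pullback around $f^{j+1}(x)$ then contains $v^-$. With $m=n-j$, this means
$$x_m^-\in B_{Q\delta}\subset T_m^-,\qquad f^j(x)=-\varphi_m^-(f^n(x)).$$
If $x_m^-<0$, then $f^m$ maps $[f^j(x),0)$ into itself, because $f^j(x)\le-\delta<f^n(x)$. This is impossible by (Trap). So $m$ is a cutting time, and $\delta\le|f^j(x)|\le Z^-(Q\delta)$. This contradicts Proposition 6 and proves the claim.

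Let $\sigma$ be the sign of $x$, and put $D=Df^{n-1}(f(x))$. If $v^\sigma\notin\psi(B_{Q\delta/2})$, then (K) gives
$$cQ\delta/D\le|f(x)-v^\sigma|\le C\delta^{s_\sigma}.$$
Otherwise $x_n^\sigma\in B_{Q\delta/2}$ and $n$ is $1$-good. Then $D\ge cD_n^\sigma$ by (K), and (G) makes $D\delta^{s_\sigma-1}$ arbitrarily large for small $\delta$.

In both cases $D\delta^{s_\sigma-1}\ge cQ$, with $c$ independent of $Q$. Multiplying $D$ by $f'(x)$ gives (5.1). ∎

**Lemma 8.** *Let $z_0,\dots,z_n$ be an orbit segment in $\Lambda$ with $z_0,\dots,z_{n-1}\notin B_\delta$, where $0<\delta\le1$. The following hold with constants independent of the segment and of $\delta$.*

*(a) If $|z_n|\le|z_j|$ for all $j$, then $Df^n(z_0)\ge c$.*

*(b) $Df^n(z_0)\ge c\delta^{s-1}$.*

*(c) If positive numbers $m_j$ satisfy $m_{j+1}\ge f'(z_j)m_j$, then $\sum_{j<n}m_j/|z_j|\le C\delta^{-1}\max_{j<n}m_j$.*

*(d) For each $\gamma\in(0,1)$, $Df^n(z_0)\ge c_\gamma\delta^s\exp(c_\gamma\delta^\gamma n)$.*

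*Proof.* Fix $\delta_0$ with $K\ge2$ on $(0,\delta_0]$. Suppose $i<j$, both $z_i$ and $z_j$ lie in $B_{\delta_0}$, and all intermediate points are farther from $0$ than both. Applying (5.1) at a scale slightly above $\max\{|z_i|,|z_j|\}$ gives
$$Df^{j-i}(z_i)\ge\min\{1,|z_i|/|z_j|\}^{s-1}.\tag{5.2}$$

For (a), use (M) until the first visit to $B_{\delta_0}$, and then (5.2) between successive closest approaches to $0$.

For (b), we may assume by (M) that $B_{\delta_0}$ is visited before time $n$. Use (a) up to the closest approach before time $n$. From there, pass repeatedly to the first closest approach among the remaining times before $n$, as long as it lies in $B_{\delta_0}$. The factors (5.2) telescope. From the last such point $z_j$, the remaining derivative is at least $c|z_j|^{s-1}$, by (L1) and (M).

For (c) and (d), fix $\theta\in(0,1]$ and put $m_*=\max_{j<n}m_j^\theta$. We first show that, for $\rho\ge\delta$,
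$$\sum_{j<n,\ |z_j|<\rho}m_j^\theta\le C_\theta(\rho/\delta)^{\theta/2}m_*.\tag{5.3}$$
Denote the sum by $S(\rho)$, and put $\kappa=1-2^{-\theta/2}$. By (5.1), there is $\rho_0=\rho_0(\theta)$ with the following property. If $\rho\le\rho_0$, $\rho/2\le|z_j|<\rho$, and $j'$ is the next visit to $B_\rho$, then $m_j^\theta\le\kappa m_{j'}^\theta$. Hence
$$S(\rho)\le S(\rho/2)+\kappa S(\rho)+m_*.$$
Since $S$ vanishes for $\rho\le\delta$, iteration proves (5.3) for $\rho\le\rho_0$.

By (M), the sum over a run of times outside $B_{\rho_0}$ is at most $C$ times the term following the run, or at most $Cm_*$ for a final run. So the whole sum is at most $C(S(\rho_0)+m_*)$. This proves (5.3) for all $\rho\ge\delta$.

Taking $\theta=1$ and summing over the shells $2^i\delta\le|z_j|<2^{i+1}\delta$ gives (c).

For (d), take $m_j=Df^j(z_0)$ and $\theta=\gamma/s$. By (5.3) and (b),
$$S_k:=\sum_{j<k}m_j^\theta\le Am_k^\theta\quad(k\le n),\qquad A=C\delta^{-\gamma}.$$
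Thus $S_{k+1}\ge(1+1/A)S_k$, and $m_n^\theta\ge A^{-1}(1+1/A)^{n-1}$. This gives (d). ∎

## 6. Almost sure exponential growth

We treat two cases together. In each, $w$ ranges over a compact interval $\Omega$ with normalized Lebesgue measure $\mathbb P$.

- *Parameter case:* $w=t$ and $x_n(w)=x_n^\sigma(t)$.
- *Phase case:* $f$ is fixed, $\Omega=I$ and $x_n(w)=f^{n-1}(w)$.

Put
$$M_n=\frac{dx_n}{dw},\qquad U_n=\sum_{j=1}^n\frac{M_j}{|x_j|},\qquad M_n^*=\max_{j\le n}M_j,\qquad \zeta_n=\frac{U_n}{M_n^*}\ge1.$$
In both cases $M_{n+1}\ge f'(x_n)M_n$ and $M_1\asymp1$. We ignore countable sets of $w$.

### A filtration

The constants in this subsection do not depend on $w$. Neither admissibility nor (G) is used.

**Lemma 9.** *There is $\theta>0$ such that, if $|w'-w|\le\theta/U_n(w)$, then*
$$\tfrac12\le x_j(w')/x_j(w)\le2\quad(j\le n),\qquad M_j(w')\asymp M_j(w)\quad(j\le n+1).$$

*Proof.* Put $\epsilon_i=M_i/(|x_i|U_n)$, evaluated at $w$, so that $\sum_{i\le n}\epsilon_i=1$. Suppose that $M_1,\dots,M_j$ differ from their values at $w$ by at most a factor $C_1$ on the given interval. Then $|x_i(w')/x_i(w)-1|\le C_1\theta\epsilon_i$ for $i\le j$.

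By (L1) and (1.1), $\log f'(x_i)$ changes by at most $CC_1\theta\epsilon_i$. In the parameter case this uses $M_i\ge c$. For small $\theta$, every product of consecutive factors $f'(x_i)$, $i\le j$, therefore changes by at most a factor $2$.

In the phase case $M_{j+1}$ is such a product. In the parameter case it is a sum of such products with coefficients $b_i\asymp1$. So the induction closes if we choose $C_1$ large and then $\theta$ small. ∎

Let $W_n(w)$ be the largest dyadic subinterval $W\ni w$ of $\Omega$ such that $x_1,\dots,x_n$ do not vanish on $\overline W$ and $|W|\sup_WU_n\le\theta$. Put $W_0=\Omega$. These intervals form a refining sequence of partitions. By Lemma 9,
$$c/U_n(w)\le|W_n(w)|\le\theta/U_n(w)\qquad(n\ge1).\tag{6.1}$$

Fix an interval $W$ of the partition $W_{n-1}$. On it, $x_n$ is increasing and $M_n$ varies by a bounded factor. If $w_*$ minimizes $|x_n|$ on $\overline W$, then $M_n/|x_n|\le C/|w-w_*|$. Hence $U_n(w)\le C/|w-w_*|$ on $W$. By (6.1),
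$$\mathbb P\big(|W|/|W_n|\ge a\ \big|\ W\big)\le C/a.\tag{6.2}$$

Let $\nu_1(w)<\nu_2(w)<\cdots$ be the times at which $W_n(w)$ changes. The interval $W_{\nu_i}$ determines both $\nu_i$ and $\nu_{i+1}$. So (6.2) bounds the conditional distribution of each successive ratio of lengths. Each change at least halves the length. By (6.1), there is a fixed $q$ such that $U_{\nu_{i+q}}\ge2U_{\nu_i}$.

Put $n_0=0$, $n_k=\nu_{2qk}$ and $W^k=W_{n_k}$. If there are only finitely many changes, keep the final interval thereafter. Let $\mathcal F_k$ be the $\sigma$-algebra generated by the intervals $W^k$. Set
$$H_k=C_2|W^{k-1}|/|W^k|,$$
with $C_2$ a large constant. Whenever the times involved are finite, (6.1) gives
$$U_{n_1}\le H_1,\qquad U_{n_{k+1}}\le H_{k+1}U_{n_k}.$$
Applying (6.2) $2q$ times gives
$$\mathbb E[H_{k+1}^\beta\mid\mathcal F_k]\le C_\beta\qquad(0<\beta<1).\tag{6.3}$$

### Drift

Let $\Omega_*$ be the set of $w$ for which the underlying map is admissible and satisfies (G), and the orbit $(x_n(w))$ stays in $\Lambda\setminus\{0\}$. The constants in the next lemma depend on the underlying map. In the phase case they are therefore uniform in $w$.

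**Lemma 10.** *Let $w\in\Omega_*$, $n\le m$ and $U_m\le BU_n$. Then:*

*(i) $|x_m|\ge c/(B\zeta_n)$ and $M_m\ge c(B\zeta_n)^{1-s}M_n^*$.*

*(ii) $m-n\le C_\gamma(B\zeta_n)^\gamma$ for every $\gamma>0$.*

*(iii) There is a threshold $\zeta_*(B)$ with the following property. If $\zeta_n\ge\zeta_*(B)$, and some $l$ satisfies $U_l\ge2U_n$ and $U_m\ge2U_l$, then $\zeta_m\le\zeta_n/B$.*

*Proof.* Choose $j\le n$ with $M_j=M_n^*$, and let $i$ minimize $|x_i|$ over $[j,m]$. By Lemma 8(a),
$$cM_j/|x_i|\le M_i/|x_i|\le U_m\le B\zeta_nM_j.$$
So $x_j,\dots,x_m$ avoid $B_\delta$, where $\delta=c/(B\zeta_n)$. Lemma 8(b) now gives (i). Since $Df^{m-j}(x_j)\le M_m/M_j\le B\zeta_n$, Lemma 8(d) gives (ii).

For (iii), suppose $\zeta_m>\zeta_n/B$. Then $M_m^*<B^2M_j$. Put $\rho=Q/\zeta_n$, with $Q$ to be chosen in terms of $B$.

Suppose $B_\rho$ is visited twice during $[j,m]$, and let $i<i'$ be the first two visits. By Lemma 8(a) and (5.1),
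$$M_{i'}\ge cK(\rho)(\delta/\rho)^{s-1}M_j.$$
Since $\delta/\rho=c/(BQ)$, this exceeds $B^2M_j$ when $\zeta_n$ is large, which is impossible.

So the orbit avoids $B_\rho$ during one of the time intervals $(n,l]$ and $(l,m]$. Applying Lemma 8(c) to that interval gives
$$U_n\le CB^2M_j/\rho=CB^2U_n/Q.$$
This is false for $Q>CB^2$. ∎

By (ii), $U_n\to\infty$ on $\Omega_*$, so all the $n_k$ are finite there.

Fix $0<\beta<1$. Define $h(u)=B^{-\beta}$ for $u\le B$, and $h(u)=u^\beta$ for $u>B$. By (6.3) with a larger exponent, we can fix $B$ so large that $\mathbb E[h(H_{k+1})\mid\mathcal F_k]\le\frac12$. Define, on all of $\Omega$,
$$X_1=H_1^\beta,\qquad X_{k+1}=1+h(H_{k+1})X_k.$$
Then
$$\mathbb E[X_{k+1}\mid\mathcal F_k]\le1+X_k/2,\qquad \sup_k\mathbb EX_k<\infty.\tag{6.4}$$

On $\Omega_*$ we always have $\zeta_{n_{k+1}}\le H_{k+1}\zeta_{n_k}$. If $H_{k+1}\le B$, Lemma 10(iii) improves this to $\zeta_{n_{k+1}}\le\max\{B\zeta_*,\zeta_{n_k}/B\}$. By induction,
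$$\zeta_{n_k}^\beta\le CX_k,\qquad (H_{k+1}\zeta_{n_k})^\beta\le CX_{k+1},\tag{6.5}$$
where $C$ depends on $w$ only through the underlying map.

**Proposition 11.** *For almost every $w\in\Omega_*$:*

1. *$\liminf\frac1n\log M_n>0$, and $U_n\le Cn^CM_n$ for some $C=C(w)$.*
2. *For every $\alpha>1$, $|x_n|\ge n^{-\alpha}$ for all large $n$.*
3. *$X_k\le16$ for infinitely many $k$, and $\limsup M_n/U_n>0$.*

*Proof.* By (6.4), the variables $\sqrt{X_k}$ are bounded in $L^2$, and
$$\mathbb E[\sqrt{X_{k+1}}\mid\mathcal F_k]\le1+\sqrt{X_k/2}.$$
The strong law for $L^2$-bounded martingale differences gives, almost surely,
$$\limsup_m\frac1m\sum_{k\le m}\sqrt{X_k}\le\frac1{1-2^{-1/2}}<4.\tag{6.6}$$
In particular $X_k\le16$ infinitely often. For these $k$, (6.5) gives some $j\le n_k$ with $M_j\ge cU_{n_k}\ge cU_j$. Such $j$ tend to infinity with $k$. This proves 3.

Lemma 10(ii) with $\gamma=\beta/2$, together with (6.5), gives $n_{k+1}-n_k\le C\sqrt{X_{k+1}}$. By (6.6), $n_k=O(k)$. Since $U_{n_{k+1}}\ge4U_{n_k}$, the sequence $U_n$ grows exponentially.

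By (6.4) and Borel–Cantelli, $X_k\le k^{1/\beta}$ for large $k$. For $n_k\le n<n_{k+1}$, it follows that
$$\zeta_n\le H_{k+1}\zeta_{n_k}\le Cn^{1/\beta^2}.$$
Lemma 10(i) with $m=n$ gives $|x_n|\ge c/\zeta_n$ and $M_n\ge c\zeta_n^{-s}U_n$. This proves 1. Letting $\beta\to1$ along a sequence proves 2. ∎

## 7. Proof of the main results

Let $f$ be admissible and satisfy (G). We first note:

**(D)** Every open interval $J\subset\Lambda$ contains a preimage of $0$.

Otherwise $\int_JDf^n\le2$ for all $n$. But $Df^n\to\infty$ almost everywhere on $J$ by Proposition 11, contradicting Fatou's lemma.

### 7.1. One tame critical orbit forces regularity

Suppose at least one critical point of $f$ is tame. Then a one-sided neighbourhood of $0$ lies in an attracting basin. By (D), the basins are dense in $I$.

In either case of §6, let $w\in\Omega_*$ be an interior point of $\Omega$ that has such an underlying map and satisfies $\limsup M_n/U_n>0$. By Lemma 9, along a subsequence, $x_n$ maps the shrinking intervals $B(w,\theta/U_n)$ with bounded distortion over intervals $B(x_n(w),c)$.

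We may assume $x_n(w)$ converges. The images then contain a fixed nondegenerate compact interval inside an attracting basin. This interval remains in an attracting basin for nearby parameters. So $w$ is not a density point of $\Omega_*$. By Proposition 11(3), the points of $\Omega_*$ whose underlying map has a tame critical point form a null set.

In the parameter case, this says that the parameters with exactly one tame critical point have measure zero. In the phase case, it says that $|\Lambda|=0$.

If both critical points are tame, then $\Lambda\cap B_\delta=\{0\}$ for some $\delta$. By (M) and Singer's argument, $f$ is regular.

### 7.2. Neither critical orbit is tame

For almost every remaining parameter, Proposition 11 applies to both critical orbits. By (2.1),
$$\frac{M_{n+1}}{D_{n+1}}=\frac{M_n}{D_n}\Big(1-\frac{b_n}{M_{n+1}}\Big)^{-1}.$$
Since $\sum1/M_n<\infty$, we get $M_n\asymp D_n$. This proves (S1), and also
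$$A_n^\sigma:=\sum_{j\le n}D_j^\sigma/|x_j^\sigma|\le Cn^CD_n^\sigma.\tag{7.1}$$

Fix an admissible map $f$ satisfying (G), (S1) and (7.1). By Singer's argument, $\Lambda=I$. We prove (S2) and (S3) using the phase case of §6, with $\beta=\frac12$.

*Step 1: uniform growth.* We claim that, for some $c,\lambda>0$ and all $w$ and $n$,
$$U_n(w)\ge ce^{\lambda n}.\tag{7.2}$$

We use binding periods as in [BC]. For $x$ near $0$ with sign $\sigma$, let $p$ be the least integer with $|f(x)-v^\sigma|A_p^\sigma>\theta$. Then $p\to\infty$ as $x\to0$. By Lemma 9, (L1) and (7.1),
$$Df^p(x)\ge c|x|^{s_\sigma-1}D_p^\sigma\ge cp^{-C}(D_p^\sigma)^{1/s_\sigma},\qquad |x|^{-1}\ge c(A_{p-1}^\sigma)^{1/s_\sigma}.$$
Let $c_1\le1$ be the constant of Lemma 8(a). By (S1), we can choose $\delta,\lambda>0$ so that both $Df^p(x)$ and $|x|^{-1}$ exceed $(2/c_1)e^{\lambda p}$ for $x\in B_\delta\setminus\{0\}$.

Split an orbit into binding periods starting in $B_\delta$ and free segments outside $B_\delta$. A free segment of length $m$ that ends in $B_\delta$ has derivative at least $\max\{c_1,c_\delta e^{\lambda_\delta m}\}$. After decreasing $\lambda$, this is at least $(c_1/2)e^{\lambda m}$. So each free segment, together with the following binding period, expands at rate at least $\lambda$.

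If $n$ lies in a free segment, (M) gives $M_n\ge ce^{\lambda n}$. If $n$ lies in a binding period starting at time $j$, then $M_j/|x_j|\ge ce^{\lambda n}$. This proves (7.2).

*Step 2: large scale.* Suppose $X_k\le16$ on $W^k$. By (6.1), (6.5) and Lemma 9, some $f^j$ with $j<n_k$ maps $W^k$, with uniformly bounded distortion, onto an interval of length at least a fixed $c_0>0$. Since $f'$ is bounded, $j\to\infty$ uniformly as $k\to\infty$. By Proposition 11(3), every interval in $I$ contains such intervals $W^k$ with $k$ arbitrarily large.

Divide $I$ into finitely many closed intervals of length less than $c_0/2$. Every interval has a subinterval that a positive iterate maps homeomorphically onto one of these. Following such coverings eventually produces a cycle. Hence eventually periodic points are dense in $I$.

*Step 3: the induced map.* By (D), we can choose finitely many preimages of $0$, of orders at most $N_0$, that meet every subinterval of $I$ of length $c_0/3$. Choose $\rho$ so small that $B_{2\rho}\subset I$ and that the corresponding inverse branches are defined on $B_{2\rho}$, with images shorter than $c_0/3$.

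Take eventually periodic points in $(-\rho,0)$ and $(0,\rho)$. Let $V\ni0$ be the component of the complement of their orbits. Then $V\subset B_\rho$, and the orbit of $\partial V$ never enters $V$. So every diffeomorphic pullback of $V$ is contained in $V$ or disjoint from it.

Fix a large $N_1$. Let $R(x)$ be the least $n\ge N_1$ such that $f^n(x)\in V$ and the inverse branch sending $f^n(x)$ to $x$ is defined on $B_{2\rho}$. By the nesting property just noted, $R$ is constant on the corresponding pullback $J$ of $V$, and $J\subset V$ if $x\in V$.

Thus $F=f^R$, restricted to $V$, has full branches onto $V$. By (K), it satisfies $|F''|/(F')^2\le2/\rho$. By (D), the intervals $J\subset V$ are uniformly short when $N_1$ is large. So we may assume $F'\ge2$.

*Step 4: exponential tails.* Let $E_k$ be the union of those intervals $W^k$ on which $R\le n_k+N_0$ fails on a set of positive measure. These sets decrease with $k$.

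Suppose $k$ is large and $X_k\le16$ on $W^k$. By Steps 2 and 3, $W^k$ contains an interval of relative length at least a fixed $\kappa>0$ on which $R\le n_k+N_0$. Fix $r$ with $2^{-r}\le\kappa/4$. Since $|W^{k+r}|\le2^{-r}|W^k|$,
$$\mathbb P(E_{k+r}\mid\mathcal F_k)\le1-\kappa/2\quad\text{on }\{X_k\le16\}.$$
By (6.4), $\mathbb E[X_{k+r}\mid\mathcal F_k]\le2+X_k/2$. With $L=40/\kappa$, it follows that
$$\mathbb E\big[(L+X_{k+r})1_{E_{k+r}}\mid\mathcal F_k\big]\le(1-c)(L+X_k)1_{E_k}.$$
Indeed, the left side is at most $L(1-\kappa/4)$ where $X_k\le16$, and at most $L+5X_k/8$ elsewhere. Hence $\mathbb P(E_k)\le Ce^{-ck}$.

By (7.2), $n_k\le C+C\sum_{i\le k}\log H_i$. By (6.3) and Markov's inequality, $\mathbb P(n_k>C'k)\le e^{-k}$ for a suitable $C'$. Therefore
$$|\{x\in I:R(x)>n\}|\le Ce^{-cn}.\tag{7.3}$$

*Step 5: conclusion.* We apply Young's theorems [Yo]. A tower over a full-branch expanding map with bounded distortion and exponential return tails has an ergodic invariant probability equivalent to its reference measure. If the return times have greatest common divisor $1$, then exponential decay of correlations and the central limit theorem hold for Hölder observables. If the divisor is $d$, they hold for the $d$-th iterate on each of the $d$ cyclic classes.

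Hölder functions on $I$ lift to Hölder functions on our tower. Indeed, for $x,y$ in one branch and $j\le R$, (K) gives $|f^j(x)-f^j(y)|\le C|F(x)-F(y)|$.

The projected measure $\mu$ is absolutely continuous and ergodic, and its basin contains almost every point of $V$. By (7.3), its basin has full measure in $I$, which also gives uniqueness. Positivity of the Lyapunov exponents is Proposition 11(1). This proves (S2) and (S3), and completes the proof of Theorem A. ∎

### 7.3. Proof of Corollary B

We have shown that almost every map in a monotone family is admissible, satisfies (G), and either has two tame critical points or satisfies (S1) and (7.1). These are Borel conditions on the map, and they imply that it is regular or stochastic. So Fubini's theorem gives the dichotomy in part 1. It also gives it in part 2, since $t\mapsto m_t\circ f_\lambda$ is a monotone family on an interval around $0$ that does not depend on $\lambda$.

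It remains to exclude infinite renormalizability. Let $J\ni0$ be a renormalization interval, so that the first return map to $J$ is $f^a$ on its left half and $f^b$ on its right half. Under repeated renormalization, $\min\{a,b\}\to\infty$ [MM, Lemma 3.2]. On the other hand, if a cycle of period $m$ meets $\overline J$, then $\min\{a,b\}\le m$. So it suffices to find one cycle that meets every $\overline J$.

If $f$ is regular, the cycle attracting $0^-$ does so, because the critical orbit returns to $\overline J$ infinitely often.

If $f$ is stochastic, (7.3) and the expansion of $F$ show that some subinterval of $J$ is mapped diffeomorphically onto $V$. Thus $V$ lies in an image of one half of $J$, taken no later than its return time. Since $0\in V$, this forces $V\subset J$. Any fixed point of $F$ then gives the required cycle. ∎
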